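\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\w}{\mathbf w}
\newcommand{\SLC}{SL(2,\mathbb C)}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Seifert surgery and finite slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that one Dehn filling of a hyperbolic knot exterior has finite
fundamental group and that another is an irreducible non-Haken Seifert
manifold. We prove that the two slopes are at distance at most $4$. The bound
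drops to $3$ if the first filling is a prism manifold, and to $2$ if it is a
lens space. All three bounds are sharp. The proof corrects the contribution of
each ideal point to the Culler-Shalen norm by a signed count of real branches.
The result is a convex function which vanishes at both slopes.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a {\em hyperbolic knot exterior}: a compact, connected,
orientable $3$-manifold with torus boundary whose interior has a complete
hyperbolic metric of finite volume. A {\em class} is a primitive element of
$L=H_1(\p M,\Z)$. We write $M(v)$ for the Dehn filling along a class $v$, and
$\Delta(v,v')=|v\cdot v'|$ for the distance between two classes. We call $v$
{\em exceptional} if $M(v)$ is not hyperbolic, and {\em finite} if
$\pi_1(M(v))$ is finite.

We call $v$ a {\em Seifert class} if $M(v)$ has finite first homology and is
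Seifert fibred over $S^2$ with at most three cone points. These are the
irreducible non-Haken Seifert manifolds. By geometrization, finite classes are
Seifert classes. A finite class has type C if $\pi_1(M(v))$ is cyclic.
Otherwise it has type D, T, O or I, according as the base orbifold is
$S^2(2,2,n)$, $S^2(2,3,3)$, $S^2(2,3,4)$ or $S^2(2,3,5)$.

A basic problem on Dehn surgery is to find, for each two kinds of exceptional
filling, the largest possible distance between their slopes \cite{g}. The answer
is $1$ for two cyclic fillings \cite{cgls}, $2$ for a cyclic and a finite
filling \cite{bz1}, and $3$ for two finite fillings \cite{bz3}. It has remained
unknown for a cyclic or finite filling paired with a small Seifert filling. The
largest distances observed for these two pairs are $2$ and $4$ \cite{mp}, and
Dunfield expects these to be the true values \cite[Section 3]{d}. When the base
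is a hyperbolic triangle orbifold, the bound recorded there is only the general
bound $8$ of Lackenby and Meyerhoff \cite{lm}.

Our main result gives the expected values.

\begin{thm}\label{main}
Let $M$ be a hyperbolic knot exterior, $\alpha$ a finite class and $\beta$ a
Seifert class. Then $\Delta(\alpha,\beta)\le 4$. Moreover,
\begin{enumerate}
\item if $\alpha$ has type C, then $\Delta(\alpha,\beta)\le2$;
\item if $\alpha$ has type D, then $\Delta(\alpha,\beta)\le3$.
\end{enumerate}
\end{thm}

Each of the three bounds is attained. The theorem does not cover a small
Seifert filling with infinite homology, which can occur only along the rational
longitude. The proof also shows that the slopes between $\alpha$ and $\beta$ are
exceptional.

\begin{thm}\label{between}
Let $\alpha$ be a finite class and $\beta$ a Seifert class with
$q=\Delta(\alpha,\beta)\ge3$. After a change of signs there is a class $\gamma$
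with $\beta=\alpha+q\gamma$, and $\alpha+j\gamma$ is exceptional for
$0\le j\le q$.
\end{thm}

Gordon conjectured that, apart from four manifolds, exceptional slopes are at
distance at most $5$ \cite{g}. Combined with work of Boyer, Gordon and Zhang,
Theorem~\ref{main} gives the following case of this conjecture.

\begin{cor}\label{five}
Let $\alpha$ be a finite class and $\delta$ an exceptional class. Suppose that
$M(\delta)$ has finite first homology and is not a union of two twisted
$I$-bundles over the Klein bottle. Then $\Delta(\alpha,\delta)\le5$.
\end{cor}

We start from an idea of Ishikawa, Mattman and Shimokawa \cite{ims}. They
compute the Culler-Shalen norm of an exceptional class from the zeros of a trace
function, and then compare two classes one pole at a time. For a Seifert class
the count of zeros includes the number of non-abelian characters of the filling
\cite{bb}. This number is unbounded, and it remains in their estimates.

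We show that this number can itself be distributed over the ideal points, up to
a linear function of the class. The reason is that the characters of a small
Seifert manifold are real and that their Reidemeister torsions all have the same
sign. The comparison at each ideal point then becomes a convexity inequality.

The agreement of signs goes back to Fintushel and Stern \cite{fs} and Freed
\cite{f}. Oriented curves of $SU(2)$-characters were studied by Herald \cite{h}
and related to torsion by Dubois \cite{db}. The idea of counting $SU(2)$- and
$SL(2,\R)$-characters together, after resolving the reducible locus, is due to
Dunfield and Rasmussen \cite{dr}. Seifert fillings with other base orbifolds are
treated by character varieties in \cite{bz2,b}.

Section~\ref{secCS} sets up the character variety and the torsion, and quotes
the results we need. The proofs are in Section~\ref{secpf}, and examples showing
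sharpness are in Section~\ref{secex}.

\section{Character variety, torsion, and exceptional surgery}\label{secCS}

We assume from now on that $M$ has a finite class, so that $b_1(M)=1$. General
references are \cite{cs} and \cite[Chapter 1]{cgls}.

For $v\in L$, let $I_v$ be the trace function on the $\SLC$-character variety of
$M$, and put $f_v=I_v^2-4$. A common eigenline of the peripheral subgroup
determines eigenvalues $z_v$, and $f_v=(z_v-z_v^{-1})^2$. We write $v^\circ$ for
the traceless part of the image of $v$. Commuting matrices have proportional
traceless parts, and $f_v=(v^\circ/v'^\circ)^2f_{v'}$.

Let $D$ be a curve of characters and $\tilde D$ its smooth projective model. The
order of zero of $f$ at $x\in\tilde D$ is $Z_x(f)$. An ideal point is a
{\em hole} if all the $I_v$ are finite there. Let $\mathcal I$ be the set of the
other ideal points. For $x\in\mathcal I$, choose an eigenline near $x$ and let
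$\nu_x(v)$ be the order of pole of $z_v^2$, a zero counting negatively. Then
$\nu_x$ is a homomorphism from $L$ onto $k_x\Z$ for some even $k_x>0$. The
Culler-Shalen seminorm is
\begin{equation}\label{norm}
\|v\|=\deg f_v=\sum_{x\in\mathcal I}|\nu_x(v)|.
\end{equation}
A class $v$ with $\nu_x(v)=0$ is a boundary class, and $z_v(x)$ is a root of
unity \cite{cgls,ccgls}.

Let $Z$ be the set of characters of non-abelian representations of $\pi_1(M)$.
A class $v$ is {\em trivial} at $\chi\in Z$ if some non-abelian representation
with character $\chi$ sends $v$ to $\pm I$. We call $\chi$ {\em $\p$-trivial} if
some such representation sends all of $L$ to $\pm I$. That representation has
finite image, so it is irreducible and unitary.

The group $H=\Hom(\pi_1(M),\{\pm1\})$ acts on $Z$. Put $h=|H|$. For $\eta\in H$,
a point is {\em $\eta$-real} if it is fixed by $\chi\mapsto\eta\bar\chi$. For
$\eta=1$ we simply say {\em real}.

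\medskip
We next describe the torsion; see \cite{po,t}. Fix a real volume form on
$\g=\mathfrak{sl}(2,\C)$. Extend a class $v$ to a positively oriented basis
$(v,v^*)$ of $L$. Choose a Heegaard splitting of $M$ of genus $n+1$, and let $F$
be the fundamental group of its handlebody. The Heegaard surface has standard
generators $a_i,b_i$ with
\begin{equation}\label{surf}
\prod_{i=0}^n[a_i,b_i]=1,\qquad
\pi_1(M)=F/\langle\!\langle a_1,\dots,a_n\rangle\!\rangle,\qquad
a_0=v,\quad b_0=v^*.
\end{equation}
After stabilizations and handle slides, $b_1,\dots,b_n$ generate $\pi_1(M)$.

A non-abelian representation $\rho$ of $\pi_1(M)$ fixes no non-zero vector of
$\g$. So a slice $U\subset\Hom(F,\SLC)$ transverse to its conjugacy class has
dimension $3n$, and it inherits a volume form. The representations of $\pi_1(M)$
in $U$ are the zeros of
\[
m=(\log a_1,\dots,\log a_n):U\to\g^n .
\]
At a zero, the kernel and cokernel of $dm$ are $H^1(M;\g)$ and $H^2(M;\g)$.
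Evaluation of a $2$-cochain on the boundary torus is the surjection
\[
\p:\g^n\to\g,\qquad \p\zeta=\sum_{i=1}^n(1-\Ad b_i)\zeta_i .
\]
The volume forms give an isomorphism $\det H^1(M;\g)\cong\det H^2(M;\g)$, which
is the Reidemeister torsion of $M$. Changing $v$ or the splitting multiplies it
by a sign independent of $\rho$. We absorb this sign in the volume form of $U$.

Suppose that $\dim H^1(M;\g)=1$ and that $\rho(L)$ is diagonal but not central.
Put $P=\operatorname{diag}(1,-1)$, the first axis being the chosen eigenline.
Define a tangent vector $\w$ and numbers $T_v$ by
\[
\adj(dm)\,\zeta=\tr(P\,\p\zeta)\,\w,\qquad T_v=(d\log z_v^2)(\w),
\]
where $\adj$ is the adjugate. The vector $\w$ is determined by the torsion and
changes sign with the eigenline. Hence $T_v$ is independent of the eigenline and
linear in $v$. Up to normalization it is Porti's torsion of $(M,v)$.

\medskip
To handle reducible characters, remove the characters of central representations
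from the character variety of $F$, and blow up the reducible locus. Call the
result $W$. It has the following smooth charts. Near a reducible character, make
a non-central free generator diagonal. Let $y_j$ and $y_j'$, $1\le j\le n$, be
the upper right and lower left entries of the other generators. Normalize one
$y_j$ to be $1$, let $t$ be one of the $y'_j$, and use the remaining $y_j'/t$ as
coordinates. The exceptional divisor is $t=0$, and it carries non-abelian upper
triangular representations.

The traceless parts of the elements of $F$ generate a vector bundle $\mathcal G$
on $W$. In a chart it consists of the traceless matrices whose lower left entry
is divisible by $t$. Both $W$ and $\mathcal G$ are invariant under $H$ and
complex conjugation.

The zero set of $m$, viewed as a section of $\mathcal G^n$, maps properly onto
$Z$. Its fibre over a reducible character is
$\mathbb PH^1(M;\C_\psi)\times\mathbb PH^1(M;\C_{\psi^{-1}})$, where $\psi$ is
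the square of a diagonal character. The two cohomology groups have equal
dimension by duality. If $\psi$ is trivial on $L$ and $\alpha$ is a finite
class, they are complex conjugate, and evaluation on $\alpha$ embeds each of
them in $\C$.

The set $Z$ is closed, because it does not accumulate at a central character
(compare \cite{b}). Otherwise there would be non-abelian representations tending
to the trivial one. Let $\zeta_j$ be the logarithms of the generators, and put
$r=\max|[\zeta_i,\zeta_j]|$. Since $b_1(M)=1$, the relators and the
Campbell-Hausdorff formula put all the $\zeta_j$ within $O(r)$ of one line. This
gives $r=o(r)$, which is absurd.

\medskip
We will use the following results.

\begin{thm}[Theorems 2.0.3 and 2.4.3 of \cite{cgls}, and \cite{wu}]\label{top}
Let $\Delta(\alpha,\beta)\ge2$.
\begin{enumerate}
\item If $M(\alpha)$ and $M(\beta)$ are irreducible and non-Haken, then neither
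$\alpha$ nor $\beta$ is a boundary class.
\item Let $S\subset M$ be a connected closed essential surface, and let $N$ be
the side of $S$ containing $\p M$. If $S$ compresses in $N(\alpha)$ and in
$N(\beta)$, then an incompressible annulus in $N$ joins $S$ to a class on $\p M$
at distance at most $1$ from both $\alpha$ and $\beta$.
\end{enumerate}
\end{thm}

\begin{thm}\label{known}
Let $\alpha$ be a finite class.
\begin{enumerate}
\item {\rm\cite{bgz1}} If $M(\delta)$ is reducible, then
$\Delta(\alpha,\delta)\le1$.
\item {\rm\cite{bgz2,bgz3,bgz4}} Suppose that $M(\delta)$ is toroidal and that
no punctured torus of slope $\delta$ is a fibre or semi-fibre of $M$. Then
$\Delta(\alpha,\delta)\le5$.
\item {\rm\cite{ghmty}} If $M$ has nine or more exceptional slopes, then it is
the figure eight knot exterior.
\end{enumerate}
\end{thm}

The only finite slope of the figure eight knot is its meridian, so the exception
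made for that knot in \cite{bgz4} does not arise in (2). Theorem~\ref{known}
enters the proof of Theorem~\ref{main} only to lower the bound from $6$ to $4$
for types O and I.

\section{Proofs}\label{secpf}

Fix a finite class $\alpha$ and a Seifert class $\beta$ with
$q=\Delta(\alpha,\beta)\ge3$. A class at distance $1$ from both is
$\pm(\beta\pm\alpha)/q$. So there is at most one up to sign, and we call it
$\gamma$ when it exists. A class is {\em admissible} if it is $\pm\gamma$ or is
at distance $1$ from $\gamma$. If $\gamma$ does not exist, every class is
admissible.

Call $\chi\in Z$ a {\em filling character} if $\alpha$ or $\beta$ is trivial at
$\chi$ but $\chi$ is not $\p$-trivial. Let $X$ be the union of the curves in $Z$
that contain a filling character. It is invariant under $H$ and complex
conjugation. From now on $\mathcal I$ and $\|\cdot\|$ refer to $X$. Let $A$ be
the number of characters in $Z$ at which $\alpha$ is trivial.

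Everything will follow from the next proposition.

\begin{prop}\label{prop}
After changing the signs of $\alpha$ and $\beta$, there are integers $e_x$, a
linear form $\ell$ and a constant $s$ with the following properties. We have
$|e_x|\le2$, and $e_x=0$ unless $x$ is real. Define convex functions on
$L\otimes\R$ by
\[
\phi_x=\max\Big\{|\nu_x+e_x|,\ k_x+\frac{e_x\nu_x}{k_x}\Big\},\qquad
\Phi=\sum_{x\in\mathcal I}\phi_x-\ell-s,\qquad \mathcal N=\|\cdot\|-\ell .
\]
\begin{enumerate}
\item $\Phi(\alpha)=\Phi(\beta)=0$ and $\Phi(-\alpha)=4A$.
\item If $v$ is admissible then $\Phi(v)\ge0$, and if in addition $M(v)$ is
hyperbolic then $\Phi(v)\ge4h$. Also
$\Phi(\pm\gamma)\ge\sum_{\nu_x(\gamma)=0}k_x$.
\item $\mathcal N(v)\ge2h$ for $v=\pm\gamma$, and for every class $v$ if
$\gamma$ does not exist.
\end{enumerate}
\end{prop}

Since $|e_x|\le k_x$, we have $\phi_x=|\nu_x|+e_x\sgn\nu_x$ where
$|\nu_x|\ge k_x$, and $\phi_x=k_x$ where $\nu_x=0$. Hence, for every class $v$,
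\begin{equation}\label{ray}
\Phi(rv)=\Phi(v)+(r-1)\mathcal N(v)\qquad(r\ge1).
\end{equation}
We prove the proposition after five lemmas.

\begin{lem}\label{seif}
Let $v$ be a Seifert class. Up to conjugacy there are finitely many non-abelian
representations $\rho$ with $\rho(v)=\pm I$. For each of them the character is
real, $\Ad\rho$ factors through the base orbifold group, and $H^*(M(v);\g)=0$.
The torsion of $M(v)$, computed with a fixed ordered and oriented cell
structure, is real and has a sign independent of $\rho$.
\end{lem}

\begin{proof}
Write $M(v)=(Q\times S^1)\cup V_1\cup V_2\cup V_3$. Here $Q$ is a pair of pants
with boundary loops $g_1,g_2,g_3$, the fibre is $g_0$, and the solid torus $V_i$
has meridian $g_i^{p_i}g_0^{q_i}$ with $p_i\ge1$. Let $\bar\rho$ be the induced
representation in $PSL(2,\C)$.

Suppose $\bar\rho(g_0)\ne1$. The image centralizes $\bar\rho(g_0)$ and fixes no
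vector of $\g$. So $\bar\rho(g_0)$ has order two, and some $\bar\rho(g_i)$
reverses its axis. Then $p_i$ is even and $q_i$ is odd, which forces
$\bar\rho(g_0)=1$, a contradiction. Hence the $\bar\rho(g_i)$ have orders
dividing the $p_i$, and none of them is trivial since $\rho$ is non-abelian.
This proves finiteness and reality.

Let $\zeta_i\in\g$ span the vectors fixed by $g_i$. The traces of $g_1,g_2,g_3$
have independent differentials at a non-abelian representation of $\pi_1(Q)$. So
$H_*(Q;\g)$ has the basis $g_i\otimes\zeta_i$, all in degree one. Give
$H_*(Q\times S^1;\g)$ the product basis. For $V_i$ and $\p V_i$ use integral
homology bases tensored with $\zeta_i$. The Mayer-Vietoris maps are then
invertible integer matrices independent of $\rho$. In particular $M(v)$ is
acyclic.

In these bases $Q\times S^1$ and $\p V_i$ have torsion $\pm1$. The solid torus
$V_i$ has torsion $\pm(4\sin^2(\theta_i/2))^{-1}$, where $\theta_i$ is the
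rotation angle of its core. These signs, and the sign in the Mayer-Vietoris
formula \cite{t}, depend only on the cell structure and on the dimensions of the
homology groups. So they do not depend on $\rho$.
\end{proof}

A real point of $\tilde X$ is the end of two real {\em half-branches}. If
$f_v\to0$ along a half-branch $b$ and $f_v\not\equiv0$ on $b$, put
\[
\sgn_v(b)=-\sgn(f_vT_v).
\]
We use the same notation for $\eta$-real half-branches.

\begin{lem}\label{local}
Let $v\in\{\alpha,\beta\}$ be trivial at $\chi$. There is a real number
$\kappa_v(\chi)\ne0$, with sign independent of $\chi$, such that the following
hold.
\begin{enumerate}
\item Suppose $\chi$ is not $\p$-trivial. Then $Z$ has a single branch at
$\chi$, with local coordinate $u=v^\circ/v^{*\circ}$, and $\dim H^1(M;\g)=1$
along it. If $f_v\not\equiv0$ on this branch, then
\[
T_v=-\kappa_v(\chi)\,\frac{1+O(u)}{2u}\,\frac{df_v}{du}.
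\]
In particular $\sgn_v(b)=\sgn\kappa_v$ for both real half-branches.
\item Suppose $\chi$ is $\p$-trivial. There are real linear forms
$\lambda_1,\lambda_2,\lambda_3$ on $L$ with $\lambda_i(\alpha)=1$,
$\lambda_1(\alpha^*)\le\lambda_2(\alpha^*)\le\lambda_3(\alpha^*)$ and
\[
\sgn\kappa_\beta=
\sgn\big(\kappa_\alpha\lambda_1(\beta)\lambda_2(\beta)\lambda_3(\beta)\big).
\]
Each branch of a curve in $Z$ at $\chi$ has a type
$\lambda\in\{\lambda_i\}$: along it,
$\log(\pm\rho(v'))/\log(\pm\rho(\alpha))\to\lambda(v')$ for all $v'\in L$. If
all branches of type $\lambda$ lie in $X$, then the real half-branches of type
$\lambda$ satisfy
\[
\sum_b\sgn_\alpha(b)=2\sgn\kappa_\alpha\sum_{\lambda_i=\lambda}(-1)^{i+1}.
\]
The same holds for $\eta$-real half-branches if $\eta\chi=\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
Use a splitting adapted to $v$, and put $\mu=\log(\pm a_0)$ and $c=b_0$. By
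Lemma~\ref{seif} the cochain complex of $M(v)$ gives an exact sequence
\begin{equation}\label{exact}
0\to T_\rho U\xrightarrow{\ (d\mu,\,dm)\ }\g\oplus\g^n
\xrightarrow{\ (1-\Ad c)+\p\ }\g\to0 .
\end{equation}
Let $m'$ be a linear projection of $m$ to $\ker\p$. Then $(\mu,m')$ are
coordinates on $U$. Since $\p$ is onto, the equation $m=0$ is equivalent to
$m'=0$ together with $\prod_{i\ge1}[a_i,b_i]=1$. By \eqref{surf} we are left
with the equation
\[
\Theta(\mu):=\mu-\Ad_{c(\mu)}\mu=0,\qquad \mu\in\g .
\]
These changes of coordinates multiply the torsion by a holomorphic unit. Hence
\[
T_v=\kappa\cdot\tr\adj(d\Theta)
\]
for a unit $\kappa$. Its value $\kappa_v(\chi)$ at $\rho$ is, up to a fixed sign
and inversion, the torsion of \eqref{exact}. By Lemma~\ref{seif} its sign is
independent of $\chi$.

(1) Here $c^\circ\ne0$. The zeros of $\Theta$ form the smooth curve
$\mu=uc^\circ$, and $d\Theta$ has rank two along it. This $u$ differs from the
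one in the statement by a factor tending to $\pm1$. If $\chi$ is reducible, then
$H^1(M;\C_{\psi^{\pm1}})$ is one-dimensional. This was noted in
Section~\ref{secCS} when $\psi$ is trivial on $L$, and otherwise the group equals
the cohomology of the triangle group. So $Z$ has no other branch at $\chi$.

The identity $\adj(1-\Ad c)\zeta=-2\tr(c^\circ\zeta)\,c^\circ$ holds for
diagonal $c$, hence for all $c$. Along the curve we therefore have
\[
\adj(d\Theta)\zeta=-2(1+O(u))\tr(c^\circ\zeta)\,\frac{d\mu}{du}.
\]
Take the trace, and use $c^\circ=\mu/u$ and $f_v\sim2\tr\mu^2$.

(2) Take $v=\alpha$. Then $c=\pm\exp(\Lambda\mu+O(|\mu|^2))$ for an endomorphism
$\Lambda$ of $\mathfrak{su}(2)$. Its graph is the image of $H^1(M)$ in
$H^1(\p M)$. That image is isotropic, so $\Lambda$ is symmetric. Let the
$\lambda_i(\alpha^*)$ be its eigenvalues.

For either choice of $v$, the number $\kappa_v(\chi)$ is the torsion of $M$ in
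the bases given by $d\mu:H^1\to\g$ and $-\p:H^2\to\g$. If
$\beta=a\alpha+a'\alpha^*$, the first bases for $\alpha$ and $\beta$ differ by
$a+a'\Lambda$. This gives the formula for $\sgn\kappa_\beta$.

We have $\Theta=[\mu,\Lambda\mu]+O(|\mu|^3)$. So each branch is tangent to an
eigenspace of $\Lambda$, which defines its type. On a small sphere in the real
form of $\g$, the map $\Theta$ is a section of the plane field orthogonal to
$\mu+\Ad_c\mu$. The sum in the statement is the signed count of its zeros near
one eigenspace.

This count is unchanged by a homotopy to $[\mu,\Lambda'\mu]$, where $\Lambda'$
is close to $\Lambda$, has distinct eigenvalues $\lambda_i'$, and shares an
orthogonal eigenbasis with $\Lambda$. On the $i$th eigenline of this model,
\[
\tr\adj(d\Theta)=-2\tr\mu^2\prod_{k\ne i}(\lambda'_k-\lambda'_i).
\]
So each of its two half-lines has sign $(-1)^{i+1}\sgn\kappa_\alpha$.

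If $\eta\chi=\chi$, then $\eta$ acts on $\mathfrak{su}(2)$ by an orthogonal
involution commuting with $\Lambda$. Choose a common eigenbasis. Its lines are
also $\eta$-real, and the same computation applies.
\end{proof}

The next lemma lets us allow closed essential surfaces in $M$.

\begin{lem}\label{hole}
If a curve in $Z$ has a hole $x$, then $\gamma$ exists, and
$\gamma^\circ/\alpha^\circ$ and $\gamma^\circ/\beta^\circ$ vanish at $x$.
\end{lem}

\begin{proof}
The hole gives a non-trivial action of $\pi_1(M)$ on the tree of a valued field,
and $L$ fixes a vertex. Among closed dual surfaces $S$, minimize the sum of
$(g-1)^2$ over the components of genus $g\ge2$. Then minimize the number of
components. The resulting surface is non-empty and essential
\cite[Section 1.3]{cgls}.

Each component separates $M$ and compresses in $M(\alpha)$ and $M(\beta)$. By
Theorem~\ref{top}(2), $\gamma$ exists and an annulus joins it to $S$. After
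removing trivial circles and passing to a subannulus, we obtain an annulus $R$
from $\gamma$ to a component $S_1$, with interior disjoint from $S$. So $\gamma$
fixes an edge $e$ dual to $S_1$.

Suppose that $\gamma^\circ/\alpha^\circ$ does not vanish at $x$. Then the matrix
of $\alpha$ is a combination of $I$ and the matrix of $\gamma$, with coefficients
in the valuation ring. So $\alpha$ fixes $e$, and hence $L$ does. The group of
$S_1\cup R\cup\p M$ therefore fixes $e$.

We may now map a neighbourhood of $R\cup\p M$ to the far side of the midpoint of
$e$. This gives a new dual surface. In it $S_1$ is replaced by the surface
$S_1'$ of the same genus obtained by cutting $S_1$ along $R$ and running around
$\p M$.

Let $N$ be the piece of $M$ cut along $S$ that contains $\p M$. Let
$N'\subset N$ be the complement of the neighbourhood of $R\cup\p M$. Since
$\Delta(\alpha,\gamma)=1$, we have $N'\cong N(\alpha)$. The surface $S$
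compresses in $M(\alpha)$, and an innermost disc lies in $N(\alpha)$. So $\p N'$
compresses in $N'$. Compressing the new dual surface lowers the complexity, a
contradiction. The argument for $\beta$ is the same.
\end{proof}

\begin{lem}\label{curves}
The functions $f_\alpha$ and $f_\beta$ are non-constant on each component of
$X$, and $f_\gamma\not\equiv0$ there if $\gamma$ exists. If an irreducible curve
$D\subset Z$ is not contained in $X$, then $\gamma$ exists and is trivial at
every point of $D$.
\end{lem}

\begin{proof}
Let $D\subset Z$ be any irreducible curve. Suppose that $v^\circ/\alpha^\circ$
has a pole at a non-ideal point, for some $v\in L$. Lifting $D$ to $W$, we see
that the section $\alpha^\circ$ of $\mathcal G$ vanishes there, so $\alpha$ is
trivial. By Lemma~\ref{local}(2) the point is not $\p$-trivial. By
Lemma~\ref{hole} there is no pole at a hole. The same applies to $\beta$. Thus:
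\begin{quote}
$(*)$ Outside $\mathcal I$, the poles of $v^\circ/\alpha^\circ$ (respectively
$v^\circ/\beta^\circ$) lie at filling characters where $\alpha$ (respectively
$\beta$) is trivial.
\end{quote}

Suppose all the $I_v$ are constant on $D$. Then all its ideal points are holes.
At a filling character where $\alpha$ is trivial the image is finite, so
$f_{\alpha^*}\ne0$ and $f_\alpha$ is non-constant. Hence $D$ has no such
character. The function $\gamma^\circ/\alpha^\circ$ then has zeros and no poles,
so it vanishes identically.

Suppose next that some $I_v$ is non-constant and that $D\not\subset X$. By
Theorem~\ref{top}(1), $f_\alpha$ and $f_\beta$ are non-constant. By $(*)$, the
seminorm of $D$ satisfies $\|\alpha\|=\|\beta\|\le\|v\|$ whenever
$f_v\not\equiv0$. The parallelogram with vertices $\pm\alpha,\pm\beta$ has area
$2q>4$, so it has a class $v$ in its interior. Then $f_v\equiv0$, and the
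seminorm is a multiple of $\Delta(\cdot,v)$. Minimality gives
$\Delta(\alpha,v)=\Delta(\beta,v)=1$, that is, $v=\pm\gamma$.

In both cases $\gamma$ is trivial on $D$. This cannot happen on a component of
$X$, because $\gamma$ is not trivial at a filling character.
\end{proof}

By Lemmas~\ref{local}(1) and~\ref{curves}, the vector $\w$ is defined and
non-zero at all but finitely many points of $X$. Also $Z=X$ near any point of
$X$ at which $\gamma$ is not trivial, and near every point of $X$ if $\gamma$
does not exist.

\begin{lem}\label{flow}
Let $\eta\in H$ and let $v$ be a class with $\eta(v)=1$. Let $\chi\in X$ be an
$\eta$-real character at which $v$ is not trivial, and near which $Z=X$. Then the
vector field $2\w/(z_v-z_v^{-1})$ is tangent to the $\eta$-real half-branches at
$\chi$, and it points towards $\chi$ on exactly half of them.
\end{lem}

\begin{proof}
Use a splitting adapted to $v$. For $\zeta\in\g^n$ put
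\[
\Psi(\zeta)=\tr\Big(\prod_{i\ge1}[\exp\zeta_i,b_i]\,a_0\Big)-\tr a_0 .
\]
Then $\Psi(0)=0$, and $\Psi(m)=0$ by \eqref{surf}. So the covector
$\xi=\int_0^1d\Psi_{rm}\,dr$ satisfies $\xi(m)=0$ identically. Where $m=0$ we
have $\xi(\zeta)=\tr(v^\circ\p\zeta)$. This is non-zero at every non-abelian
representation with character $\chi$.

Thus $m$ is a section of the bundle $\mathcal E=\ker\xi$, of rank $3n-1$. Over
irreducible characters the volume forms and $\xi$ give an isomorphism
$\det TW\cong\det\mathcal E$. On a transverse branch of the zero set, this
isomorphism determines the tangent vector $\mathbf v$ with
$\adj(dm)\zeta=\xi(\zeta)\mathbf v$. That is, $\mathbf v=2\w/(z_v-z_v^{-1})$.

These data extend over the exceptional divisor. Indeed $\Psi$ vanishes when all
the matrices are upper triangular, so $\xi/t$ is a regular, nowhere zero covector
on $\mathcal G^n$. In a chart the volume form of $W$ vanishes to order $n-1$ in
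$t$, that of $\mathcal G^n$ to order $n$, and $\xi$ to order $1$. So the map
$\det TW\to\det\mathcal E$ remains an isomorphism at $t=0$.

The formula for $\mathbf v$ also holds on a branch of $X$ consisting of reducible
characters. At a general point of such a branch, $H^1(M;\C_{\psi^{\pm1}})$ is
one-dimensional. Discard one of the $n$ lower left equations by means of $\xi$.
The others have independent linear parts in $y'$, so we may use them as
coordinates $y_2',\dots,y_n'$. The computations on $U$ and on $W$ then both
reduce to the same one on $y_2'=\dots=y_n'=0$, with $t=y_1'$. In particular
$T_v$ depends only on the character there.

All these data are invariant under $\chi\mapsto\eta\bar\chi$. Take a compact
neighbourhood of the fibre of the zero set over $\chi$ in the $\eta$-real locus
of $W$, with boundary meeting each half-branch once and transversely. Perturb $m$
in its interior to a transverse section of $\mathcal E$. The zero set is now a
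compact oriented $1$-manifold with one boundary point on each half-branch. As
many of these points are incoming as outgoing.
\end{proof}

Since $dI_v(\mathbf v)=T_v$, the lemma has the following consequence when $I_v$
is non-constant on every branch at $\chi$. The sum of $\sgn T_v$ over the
$\eta$-real points near $\chi$ with $I_v=I_v(\chi)\pm\varepsilon$ is the same for
both signs.

\medskip\noindent
{\it Proof of Proposition $\ref{prop}$.}
Replacing $v$ by $-v$ changes the sign of $\kappa_v$. So we may assume that
$\kappa_\alpha$ and $\kappa_\beta$ are positive. Put
$\sigma(v)=\sum_b\sgn_v(b)$, summed over all real half-branches on which
$f_v\to0$ and $f_v\not\equiv0$. We compute $\sigma$ in two ways.

\smallskip
{\em The global count.} Apart from finitely many points, the real locus of
$\tilde X$ consists of elliptic arcs, where all $|z_v|=1$, and hyperbolic arcs,
where all $z_v$ are real. Take each arc twice, once with each eigenline. Orient
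the elliptic arcs by $i\w$ and the hyperbolic arcs by $\w$. The functions
$\theta_v=\arg z_v^2$ and $l_v=\log z_v^2$ give oriented $1$-chains
\[
C_e\subset\Hom(L,\R/2\pi\Z),\qquad C_h\subset\Hom(L,\R).
\]
The derivatives of $\theta_v$ and $l_v$ along these chains are $T_v$. Hence, for
small $\varepsilon>0$,
\[
\sigma(v)=C_e\cdot\{\theta_v=\varepsilon\}-C_h\cdot\{l_v=\varepsilon\}.
\]

Consider the boundaries of the chains. At a point where all the $f_v$ vanish, the
two copies of a half-branch meet at the origin, one entering and one leaving. At
any other character near which $Z=X$, the ends cancel by Lemma~\ref{flow},
applied to a class with $f_v\ne0$. By Lemmas~\ref{hole} and~\ref{curves}, both
chains are therefore cycles if $\gamma$ does not exist. If $\gamma$ exists, their
boundaries lie in $\theta_\gamma=0$ and $l_\gamma=0$.

Put $\ell(v)=\frac1{2\pi}\int_{C_e}d\theta_v$. For a real point $x\in\mathcal I$
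with its chosen eigenline, let $e_x$ be the number of half-branches oriented
towards $x$ minus the number oriented away. Put $e_x=0$ for the other points of
$\mathcal I$.

Suppose that $\gamma$ does not exist, or that $v=\pm\gamma$. Then
$C_e\cdot\{\theta_v=r\}$ is constant for general $r\in(0,2\pi)$, so it equals its
mean $\ell(v)$. Likewise $C_h\cdot\{l_v=r\}$ is constant for general $r>0$,
because $l_v\to0$ along the ends with $\nu_x(v)=0$. Letting $r\to\infty$ gives
\begin{equation}\label{global}
\sigma(v)=\ell(v)-\sum_{x\in\mathcal I}e_x\sgn\nu_x(v).
\end{equation}
For $v=\alpha+j\gamma$ the two intersection numbers jump at the boundary points.
There $\theta_v$ and $l_v$ do not depend on $j$. So \eqref{global} holds for
these classes up to a constant independent of $j$.

\smallskip
{\em The local count.} For $x\in\tilde X$ put $o_x=\min_{v'\ne0}Z_x(f_{v'})$. On
a component where $f_v\not\equiv0$, put $j_x(v)=Z_x(f_v)-o_x$. This is even,
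since $f_v/f_{v'}$ is a square and the poles of $f_{v'}$ have even order. Group
the half-branches as follows.
\begin{itemize}
\item[(a)] Those at a character where $v$ is not trivial and near which $Z=X$.
They contribute $0$, by Lemma~\ref{flow}.
\item[(b)] Those at a point $x$ with $j_x(v)>0$. The two at $x$ contribute at
most $2\le j_x(v)$. This case includes points of $\mathcal I$, holes if
$v=\pm\gamma$, and branches of type $\lambda$ with $\lambda(v)=0$. It also
includes all branches at a character which is not $\p$-trivial but at which $v$
is trivial, since $v^\circ/v^{*\circ}$ vanishes there.
\item[(c)] The remaining ones at a $\p$-trivial character $\chi$. On a branch of
type $\lambda$ we have $T_v/T_\alpha\to\lambda(v)$. So Lemma~\ref{local}(2) gives
the contribution
\[
p_\chi(v)=2\big(\sgn\lambda_1(v)-\sgn\lambda_2(v)+\sgn\lambda_3(v)\big).
\]
As $\lambda_i(v)$ is monotone in $i$, we have $|p_\chi(v)|\le2$. If no
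$\lambda_i(v)$ vanishes, then $p_\chi(v)=2\sgn\prod_i\lambda_i(v)$. In particular
$p_\chi(\alpha)=p_\chi(\beta)=2$.
\end{itemize}

Let $\sigma^*(v)$ be the sum of the contributions (b) and of the $p_\chi(v)$ over
all $\p$-trivial $\chi\in Z$. If $\gamma$ does not exist or $v=\pm\gamma$, then
$\sigma^*(v)=\sigma(v)$.

For $v=\alpha+j\gamma$ the difference has two sources. One is the half-branches
on which $\gamma^\circ/\alpha^\circ\to0$, and on these $T_v/T_\alpha\to1$. The
other is the terms of $p_\chi$ with $\lambda_i(\gamma)=0$. Neither depends on
$j$. Both sides of \eqref{global} are odd in $v$. So, after adding to $\ell$ a
linear form vanishing on $\gamma$, equation \eqref{global} holds with $\sigma^*$
in place of $\sigma$ for every admissible class.

\smallskip
{\em Comparison.} Let $B$ be the number of $\p$-trivial characters, and put
$s=\sum_xo_x-2B$. On a component where $f_v\not\equiv0$, counting zeros gives
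$\sum|\nu_x(v)|-\sum o_x=\sum j_x(v)$. On a component where $f_v\equiv0$, we have
$\sum k_x=\deg f_{v^*}\ge\sum o_x$. Hence, for admissible $v$,
\[
\Phi(v)\ \ge\ \sum_xj_x(v)+2B-\sigma^*(v)\ \ge\sum_{x\text{ not real}}j_x(v).
\]
The first inequality is an equality for $v=\pm\alpha,\pm\beta$, which are not
boundary classes. For $v=\pm\gamma$ its two sides differ by
$\sum_{\nu_x(\gamma)=0}k_x$.

Let $v$ be $\alpha$ or $\beta$. By $(*)$ and Lemma~\ref{local}(1), $j_x(v)=0$
except at the filling characters where $v$ is trivial. Each of these has
$j_x(v)=2$ and contributes $2$ to $\sigma^*(v)$. This proves (1).

Suppose $M(v)$ is hyperbolic. Its holonomy and the complex conjugate lift to
$2h$ non-real characters of $\pi_1(M)$. They have infinite image, so they are not
$\p$-trivial, and each lies on a curve \cite[Proposition 3.2.1]{cs}. By rigidity
$f_v\not\equiv0$ on that curve. Since $v$ is admissible, $\gamma$ is not trivial
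on the curve, which therefore lies in $X$. Thus there are at least $2h$ non-real
points with $j_x(v)\ge2$. This proves (2).

For the classes in (3), $\ell(v)$ is a signed count of the real points in the
fibre $f_v=-\varepsilon$, which has $\|v\|$ points. There is a non-real point of
this fibre near each of the $2h$ discrete faithful characters of $M$. This proves
(3).
\qed

\medskip
If $\alpha$ has type D, let $\eta\in H$ be the character which is $-1$ exactly on
the reflections of the dihedral group $\pi_1S^2(2,2,n)$. It fixes every character
in $Z$ at which $\alpha$ is trivial, and $\eta(\alpha)=1$.

\begin{lem}\label{dihedral}
Suppose $\alpha$ has type D and $\eta$ is trivial on $L$. Then there are a convex
function $\Phi$ and a function $\mathcal N$ satisfying \eqref{ray} and
Proposition~$\ref{prop}(3)$, such that $\Phi\ge0$ on admissible classes and
$\Phi(\pm\alpha)=\Phi(\beta)=0$.
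\end{lem}

\begin{proof}
Let $X'$ be the union of the components of $X$ not fixed pointwise by $\eta$.
Both counts in the last proof apply to the $\eta$-real locus. Subtract them from
the counts for the real locus. The components outside $X'$ cancel, and so do the
terms $p_\chi$, by the last assertion of Lemma~\ref{local}. Define $\Phi$ and
$\mathcal N$ using $X'$, the differences of the $\ell$ and of the $e_x$, and
$s=\sum_{x\in\tilde X'}o_x$.

A point of $\tilde X'$ that is both real and $\eta$-real now carries four
half-branches. It is an isolated fixed point of $\eta$, so the invariant functions
$I_v$ and $v^\circ/v'^\circ$ have even order there. Hence $k_x$ and $j_x(v)$ are
multiples of $4$. So $|e_x|\le k_x$, and the estimate in (b) still holds.

At a filling character the local coordinate $u$ is $\eta$-invariant. So if $\eta$
fixes that character, it fixes its whole component. Thus $X'$ has no filling
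character at which $\alpha$ is trivial. Those at which $\beta$ is trivial are
real and not $\eta$-real. Finally, the discrete faithful characters lie on $X'$
and are neither real nor $\eta$-real. The comparison now goes through as before.
\end{proof}

\noindent
{\it Proof of Theorem $\ref{between}$.}
By convexity $\Phi\le0$ on the segment $[\alpha,\beta]$. Suppose that the
triangle with vertices $0,\alpha,\beta$ has a class $v$ in its interior. If
$\gamma$ exists, it is then $\pm(\alpha+\beta)/q$, and we take
$v=(\alpha+\beta)/q$. Now $rv\in[\alpha,\beta]$ for some $r>1$. But $\Phi(rv)>0$
by \eqref{ray} and Proposition~\ref{prop}, a contradiction.

So the triangle has no interior lattice point. By Pick's theorem
$\beta=\alpha+q\gamma$, where $\gamma$ is a class. The classes $\alpha+j\gamma$
are admissible, so $\Phi(\alpha+j\gamma)=0$ for $0\le j\le q$. They are
exceptional by Proposition~\ref{prop}(2).
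\qed

\medskip\noindent
{\it Proof of Theorem $\ref{main}$.}
Assume $q\ge3$, and write $\beta=\alpha+q\gamma$ as above. The midpoint of
$\beta$ and $-\alpha$ is $\frac q2\gamma$. Convexity and \eqref{ray} give
\begin{equation}\label{key}
2\Phi(\gamma)+(q-2)\,\mathcal N(\gamma)\ \le\ \Phi(\beta)+\Phi(-\alpha)=4A .
\end{equation}
The left side is positive. For type C we have $A=0$, a contradiction. This proves
(1).

\smallskip
{\em Type D.} If $\eta$ is trivial on $L$, the same arguments applied to the
function of Lemma~\ref{dihedral} give the same contradiction. So assume
$\eta(\gamma)=-1$. At an $\eta$-real point $I_\gamma$ is imaginary, so
$f_\gamma\ne0$. Hence no hole is $\eta$-real, and $Z=X$ near every $\eta$-real
character of $X$.

The $\eta$-real zeros of $f_\alpha$ are exactly the $A$ characters at which
$\alpha$ is trivial. On their $2A$ half-branches $u$ is imaginary. So
$f_\alpha>0$ there, and $T_\alpha$ has a constant sign by Lemma~\ref{local}(1).
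By Lemma~\ref{flow}, the sum of $\sgn T_\alpha$ over the $\eta$-real points with
$f_\alpha=r$ is independent of the general value $r>0$. Letting $r\to\infty$, we
find that $\mathcal I$ contains at least $A$ points which are $\eta$-real.

Let $x$ be such a point, and choose the eigenline so that $\nu_x(\alpha)>0$. If
$x$ is not real, then $e_x=0$. If it is real, it is an isolated fixed point of
$\eta$, so $I_\alpha$ has a pole of even order and $\nu_x(\alpha)\ge4$. In both
cases
\begin{equation}\label{gap}
\nu_x(\alpha)-|e_x|\ge2 .
\end{equation}
Let $n_+$, $n_0$, $n_-$ be the numbers of these points with $\nu_x(\gamma)$
positive, zero and negative.

If $\nu_x(\gamma)>0$, then
\[
\phi_x(\beta)+\phi_x(-\alpha)-2\phi_x(\tfrac q2\gamma)
=2(\nu_x(\alpha)-e_x)\ge4 .
\]
So we may add $4n_+$ to the left side of \eqref{key}. By
Proposition~\ref{prop}(2) we also have $2\Phi(\gamma)\ge4n_0$.

Suppose $\nu_x(\gamma)<0$. Since $\Phi\equiv0$ on $[\alpha,\beta]$, each $\phi_x$
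is affine on this segment. As $\nu_x$ changes by more than $2k_x$ along it,
$\phi_x$ agrees there with $\pm(\nu_x+e_x)$. By \eqref{gap} the sign is plus. So
the slope of $\phi_x(\alpha+r\gamma)$ increases by $2|\nu_x(\gamma)|\ge4$ as $r$
goes from $(0,q)$ to $+\infty$. The slope of $\Phi$ increases from $0$ to
$\mathcal N(\gamma)$. Hence $\mathcal N(\gamma)\ge4n_-$.

Since $A\le n_++n_0+n_-$, these estimates give
\[
(q-2)\,\mathcal N(\gamma)\le4n_-\le\mathcal N(\gamma).
\]
So $q\le3$, which proves (2).

\smallskip
{\em Types T, O and I.} The groups $A_4$, $S_4$ and $A_5$ have respectively one,
two and two irreducible representations in $PSL(2,\C)$, up to conjugacy. Each has
at most $h$ lifts to $\pi_1(M)$. As $\mathcal N(\gamma)\ge2h$, inequality
\eqref{key} gives $q\le4$ for type T, and $q\le6$ for types O and I.

Suppose $q\ge5$. Then \eqref{key} gives $\Phi(\gamma)\le h$ and
$\mathcal N(\gamma)\le8h/3$. The slope of $\Phi$ in the direction $\gamma$ never
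exceeds $\mathcal N(\gamma)$, so $\Phi(\beta+\gamma)<4h$. By
Proposition~\ref{prop}(2), the $q+3$ classes
\[
\gamma,\ \alpha,\ \alpha+\gamma,\ \dots,\ \alpha+(q+1)\gamma
\]
are exceptional. If $q=6$, Theorem~\ref{known}(3) says that $M$ is the figure
eight knot exterior, which has no class of type O or I. Hence every Seifert class
is at distance at most $5$ from $\alpha$.

Finally let $q=5$, and put $\delta=\alpha+6\gamma$. The manifolds $M(\delta)$ and
$M(\alpha)$ have the same first homology modulo $2$ and modulo $3$. For types O
and I, the group $H_1(M(\alpha),\Z)$ is cyclic of order prime to $3$. So
$M(\delta)$ has finite first homology, and its group does not map onto
$\Z_2*\Z_2$. Therefore $\delta$ is not the slope of a fibre or semi-fibre.

By Theorem~\ref{known}(1) and (2), $M(\delta)$ is irreducible and atoroidal. As
$\delta$ is exceptional, geometrization shows that it is a Seifert class. But
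$\Delta(\alpha,\delta)=6$, a contradiction. So $q\le4$.
\qed

\medskip\noindent
{\it Proof of Corollary $\ref{five}$.}
If $M(\delta)$ is reducible, apply Theorem~\ref{known}(1). If it is toroidal, the
hypotheses exclude a punctured torus fibre or semi-fibre of slope $\delta$, and
Theorem~\ref{known}(2) applies. Otherwise $\delta$ is a Seifert class, and we
apply Theorem~\ref{main}.
\qed

\section{Examples}\label{secex}

We show that the bounds in Theorem~\ref{main} are attained. Let $N$ be the
exterior of the three-component chain link. The fillings below, and the
hyperbolicity of the one-cusped manifolds, are read from the classification of
Martelli and Petronio \cite{mp}, whose coordinates we use.

\subsection{Cyclic slopes}
For $n\ge4$ the manifold $N(-5/2,\,-2+1/n)$ is hyperbolic. Its filling along
$\infty$ is a lens space. Its filling along $-3/2$ is Seifert fibred over
$S^2(2,3,2n-1)$, with first homology of order $2n+11$. The distance between the
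two slopes is $2$.

\subsection{Dihedral and tetrahedral slopes}
Table~\ref{tbl} lists five fillings of the hyperbolic manifold $N(1,-1/2)$. The
filling along $0$ has first homology of order $3$. It is at distance $3$ from a
slope of type D and at distance $4$ from a slope of type T.

\begin{table}[htbp]
\begin{tabular}{c|ccccc}
Slope & $-4$ & $-3$ & $-2$ & $-1$ & $0$\\ \hline
Cone orders & $(2,3,3)$ & $(2,2,5)$ & $(3,3,3)$ & $(2,4,5)$ & $(2,3,9)$
\end{tabular}
\caption{Seifert fibred fillings of $N(1,-1/2)$\label{tbl}}
\end{table}

Take $\alpha$ of slope $-4$ and $\beta$ of slope $0$, so that $\gamma$ has slope
$\infty$. The slopes between them are exceptional, as Theorem~\ref{between}
requires. Here $A\le h$ and $q=4$, so \eqref{key} forces $\Phi(\gamma)=0$ and
$\mathcal N(\gamma)=2h$. Proposition~\ref{prop}(2) then predicts that $\infty$
and $1$ are exceptional too. Indeed the first gives a lens space and the second a
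toroidal manifold.

\subsection{Icosahedral slopes}
The fillings of $N(2,-1/2)$ along $-4$ and $0$ have finite first homology and
base orbifolds $S^2(2,3,5)$ and $S^2(2,3,11)$. So the distance $4$ also occurs for
type I. This manifold and the previous one are the two examples singled out in
\cite[Section 3.3]{d}. We do not know whether the distance $4$ occurs for type O.

\end{document}
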